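# Infinitely many sign-changing solutions of the Brezis–Nirenberg problem on arbitrary domains in dimensions three, four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every smooth bounded domain the Brezis–Nirenberg problem has infinitely many sign-changing solutions, for every $\lambda>0$ in dimensions 4 and 5, and for every $\lambda\in(0,\lambda_1)$ in dimension 3. In particular, the existence question in Brezis' first open problem has a positive answer on every smooth bounded domain. No symmetry, convexity, nondegeneracy or smallness is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain with first Dirichlet eigenvalue $\lambda_1$. We consider
$$-\Delta u=\lambda u+|u|^{\frac4{n-2}}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .\tag{BN}$$

**Known results.** Positive solutions were found by Brezis and Nirenberg [BN]. The theory of sign-changing solutions divides at dimension seven.

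For $n\ge7$, radial sign-changing solutions exist in the ball [CSS]. Iacopetti [I] showed that those of least energy form a tower of two bubbles as $\lambda\to0$, and Premoselli [P] constructed towers in nonsymmetric domains. On every domain and for every $\lambda>0$, Devillanova and Solimini [DS1] obtained infinitely many solutions, and Schechter and Zou [SZ] infinitely many sign-changing ones.

For $n\le6$ the compactness theorem behind [DS1, SZ] fails. For small $\lambda$ there are no radial sign-changing solutions [ABP], and two-bubble towers are excluded for $n=4,5,6$ [IP]. The best previous results were these.

* For $n=4,5,6$, infinitely many solutions were known on symmetric domains [FJ]. On a general domain and for a given $\lambda$, only finitely many were known [DS2, CW, CSZ]. For $n=4$, existence of one solution at every eigenvalue is the subject of the recent preprint [HLWW].
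* For $n=3$, Brezis [B, Open Problem 1.1] asked whether the ball carries any nontrivial solution for $0<\lambda<\lambda_1/4$. Sun, Wei and Yang [SWY1] found infinitely many in the ball for all $\lambda>0$. They also treated sufficiently small $\lambda$, and cuboids (see [SWY2, LVWW]). They posed the question for strictly star-shaped domains as the *generalized Brezis problem*.

Whether a general domain carries infinitely many sign-changing solutions when $n\le6$ is Open Question 4 of Li, Vaira, Wei and Wu [LVWW]; see also their Open Question 2.

**Theorem.** *Let $\Omega\subset\mathbb R^n$ be any smooth bounded domain. Assume that either*

*(a) $n\in\{4,5\}$ and $\lambda>0$, or*

*(b) $n=3$ and $0<\lambda<\lambda_1$.*

*Then (BN) has infinitely many sign-changing solutions. If $\lambda<\lambda_1$, their energies are unbounded.*

We do not treat $n=6$, nor $n=3$ with $\lambda\ge\lambda_1$.

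**Method.** As in Wei–Yan [WY], the large parameter is a number $N$ of bubbles. We start from the *crown* of del Pino, Musso, Pacard and Pistoia [DMPP], which consists of one large bubble and a ring of $N$ small bubbles of the opposite sign. Musso and Wei [MW] studied its nondegeneracy by discrete Fourier analysis. We prove a version that is uniform in $N$. It allows us to replace one small bubble by another object with the same monopole and dipole moments. We use two replacements.

1. We replace the bubble by *the domain itself*, carrying a ground state. Seen from $\Omega$, the rest of the crown is a tiny cluster. The neck energies are about $N^{2-n}$, while $\lambda$ contributes about $N^{-\min(n,4)}$. This is why $n\le5$ is needed.
2. In dimension 3 there may be no ground state. We then replace the bubble by a sign-changing entire solution inverted near a nodal point, a device taken from [SWY1]. The resulting cluster has a very small monopole compared with its $L^2$ mass. For any fixed $\lambda>0$, the term $\lambda u$ can then balance the boundary repulsion at a microscopic scale.

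## 2. Two general tools

**Notation.** Let $n\in\{3,4,5\}$ and
$$\nu=\tfrac{n-2}2,\quad p=\tfrac{2n}{n-2},\quad p'=\tfrac{2n}{n+2},\quad \gamma=\tfrac{n(n-2)}4,\quad F(u)=\tfrac\gamma p|u|^p,\quad f=F'.$$
Since $p>3$, $f$ is $C^2$. Up to a constant factor, solutions of (BN) are the critical points of
$$I_\lambda(u)=\tfrac12\int(|\nabla u|^2-\lambda u^2)-\int F(u).$$
Put $\mathcal N(u,h)=F(u-h)-F(u)+f(u)h$.

On $S^n$ we use chordal distance. The operator $P=-\Delta+\gamma$ satisfies $PG(\cdot,x')=\kappa\delta_{x'}$, where $G(x,x')=|x-x'|^{2-n}$ and $\kappa=(n-2)|S^{n-1}|$.

A conformal map $\pi:S^n\to\mathbb R^n\cup\{\infty\}$ with conformal factor $\varrho$ identifies a function $u$ with $\varrho^\nu u\circ\pi$, and a right-hand side $R$ with $\varrho^{\nu+2}R\circ\pi$. It takes $-\Delta$ to $P$ and preserves $\|u\|^2=\int|\nabla u|^2$, $\|u\|_p$, $\|R\|_{p'}$ and $I_0$. We use the same letters in both pictures.

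Throughout, $N\in4\mathbb N$ is large and $b=2\pi/N$. **We write $X\lesssim Y$ for $|X|\le C(\log N)^CY$**, and $X\approx Y$ for the two-sided bound. The symbols $O$ and $o$ have their usual meaning, and $c$ denotes small positive constants.

### 2.1. Reduction by penalization

A *bubble* is a Möbius image of the solution $1$ of $Pu=f(u)$. In $\mathbb R^n$ it has the form $(2\delta)^\nu(\delta^2+|y-\xi|^2)^{-\nu}$, with *width* $\delta$ and centre $\xi$. Put $E_0=I_0(1)$.

A solution $B$ of $PB=f(B)$ is *nondegenerate* if $\ker(P-f'(B))$ is the tangent space to its Möbius orbit. Bubbles are nondegenerate. A *profile* is $B=\pm\mathfrak g1$ or $B=\pm\mathfrak gV$, where $\mathfrak g$ is a Möbius map and $V$ is one fixed nondegenerate solution. Its *envelope* is $\hat B=\mathfrak g1$. Let $\Pi_B$ be the orthogonal projection onto $\ker(P-f'(B))$. Then $\Pi_BB=0$, and $|B|+|Z|\le C\hat B$ for unit vectors $Z$ in the kernel.

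A *background* consists of a finite sum $E$ of Dirichlet eigenspaces, a constant $M>0$, and a compact family of nondegenerate critical points $u_z$, $z\in E$, of
$$J_z(u)=I_\lambda(u)+\tfrac M2\|\Pi_Eu-z\|^2 .$$
Put $\mathcal J(z)=J_z(u_z)$. Given a background and $O(N)$ profiles $B_i$, define
$$J(u)=J_z(u)+\tfrac12\sum_i\|\Pi_{B_i}u\|^2\qquad(u\in H^1_0(\Omega)).$$
Let $A\in H_0^1(\Omega)$ and $R=J'(A)$. All these data will depend on finitely many parameters.

Add one index $*$, with $B_*=u_z$ and $\hat B_*$ a fixed bubble. Set $\mathcal A=\sum\hat B_i$ and
$$\varepsilon_{ij}=\Big(\frac{\delta_i}{\delta_j}+\frac{\delta_j}{\delta_i}+\frac{|\xi_i-\xi_j|^2}{\delta_i\delta_j}\Big)^{-1},$$
which is a Möbius invariant of two envelopes. We assume that the centres stay in a compact subset of $\Omega$ and that, uniformly as $N\to\infty$,
$$\sum_{i\ne j}\varepsilon_{ij}^{2/3}+\sup_i\sum_{j\ne i}\varepsilon_{ij}^{\nu}+\big\|\mathcal A-\max_i\hat B_i\big\|_p+\Big\|A-\sum_iB_i\Big\|_p\to0 .\tag{H}$$

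We differentiate in the parameters while following the bubbles. A *variation* is a curve of parameters together with conformal maps $\pi_s$ and diffeomorphisms $\mathcal T_s$ of $S^n$. We require that $\mathcal T_0=\mathrm{id}$, that $\mathcal T_s(\pi_0^{-1}\Omega)=\pi_s^{-1}\Omega$, and that the initial velocity $X$ of $\mathcal T_s$ satisfies $\|X\|_{C^1}\lesssim1$. Put $DY=\partial_s(Y_s\circ\mathcal T_s)|_{s=0}$.

In each construction we specify a family of variations. We write
$$Y=\mathcal O(m)\quad\text{if}\quad|Y|+|DY|\lesssim m\ \text{ for all of them},$$
and similarly for norms. Such bounds can be multiplied and integrated. We assume, on $\pi^{-1}\Omega$,
$$A=\mathcal O(\mathcal A),\qquad \varrho=\mathcal O(\varrho),\qquad PZ=\mathcal O(\hat B_i^{p-1}),\tag{V}$$
where $Z$ runs through an orthonormal basis of the range of $\Pi_{B_i}$, or of $E$ if $i=*$. In the applications (V) holds because $\mathcal T_s$ carries along the centre of each concentrated profile.

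**Lemma 1.** *Assume (H), (V) and $\|R\|_{p'}=\mathcal O(\mathcal R)$ with $\mathcal R\le b^{2/3}$. For large $N$, $J$ has a nondegenerate critical point $u=A+\phi$ with $\|\phi\|\lesssim\mathcal R$, and*
$$\Phi:=J(u)=J(A)+\mathcal O(\mathcal R^2).$$
*Suppose the map from the parameters to $(z,B_1,B_2,\dots)$ is a submersion. Then $I_\lambda'(u)=0$ and $I_\lambda(u)=\Phi$ at every critical point of $\Phi$. If the profiles include bubbles of both signs, $u$ changes sign.*

*Proof. Linear theory.* Let $T_i\phi=\hat B_i^{(p-2)/2}\phi$ and $T=(T_i):H^1_0(\Omega)\to\bigoplus L^2(\mathbb R^n)$. The kernel of $T_iT_j^*$ is nonnegative and bounded by its analogue on $\mathbb R^n$. After a Möbius map the two envelopes are concentric, with ratio of widths $O(\varepsilon_{ij})$. Placing the two weights in $L^{3n/4}$ and $L^{3n/2}$, the Hardy–Littlewood–Sobolev inequality gives $\|T_iT_j^*\|\le C\varepsilon_{ij}^{1/3}$. By (H), $TT^*$ is block diagonal up to $o(1)$, and
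$$\sum_i\int\hat B_i^{p-2}\phi^2+\int\mathcal A^{p-2}\phi^2\le C\|\phi\|^2.\tag{1}$$

For each $\eta>0$,
$$\Big|f'(A)-\sum f'(B_i)\Big|\le\eta\max\hat B_i^{p-2}+C_\eta\Big(\mathcal A-\max\hat B_i+\Big|A-\sum B_i\Big|\Big)^{p-2}.$$
Hence $J''(A)=1-T^*ST+o(1)$ with $S=\bigoplus S_i$ bounded. Here $1-T_*^*S_*T_*=J_z''(u_z)$. For $i\ne*$, $1-T_i^*S_iT_i$ is the restriction of the form $I_0''(B_i)+\|\Pi_{B_i}\cdot\|^2$, which is invertible on $D^{1,2}(\mathbb R^n)$. Since $T_i$ is compact and the widths tend to zero, $T_iT_i^*$ differs by $o(1)$ from its analogue on $\mathbb R^n$.

Apply the identity $(1-XY)^{-1}=1+X(1-YX)^{-1}Y$ first to each block and then to $T$. It shows that $J''(A)^{-1}$ is uniformly bounded.

*The reduced function.* Since $\|\mathcal A\|_p^{p-3}\le CN^{1/2}$, we have $\|J''(A+\phi)-J''(A)\|\lesssim N^{1/2}\|\phi\|$ for $\|\phi\|\le1$. The contraction principle gives $\phi$. Moreover
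$$\Phi-J(A)=\int R\phi+\tfrac12\|\phi\|^2-\tfrac\lambda2\int\varrho^2\phi^2-\int\mathcal N(A,-\phi)+\tfrac M2\|\Pi_E\phi\|^2+\tfrac12\sum\|\Pi_{B_i}\phi\|^2 .$$
As $u$ is critical, we may differentiate this with $D\phi=0$. By (V) and (1), each term is $\mathcal O(\mathcal R^2)$.

*Critical points.* By the implicit function theorem, $u$ and $\Phi$ are locally functions of $(z,B_1,\dots)$. Stationarity in $z$ gives $\Pi_Eu=z$.

Let $Z=\Pi_{B_i}u$, and move $\hat B_i$ to $1$ by a Möbius map. By nondegeneracy, $Z=LB_i$ for an infinitesimal Möbius transformation $L$ of size $O(\|Z\|)$. The operator $L$ is skew-adjoint, so stationarity along $L$ gives
$$0=\langle Z,Lu\rangle=\|Z\|^2-\langle LZ,u-B_i\rangle=\|Z\|^2\Big(1+O\Big(\int\hat B_i^{p-1}|u-B_i|\Big)\Big).$$
The integral is $o(1)$ by (H), since $\int\hat B_i^{p-1}\hat B_j\le C\varepsilon_{ij}^\nu$. Thus $Z=0$, and all penalties vanish together with their gradients. The smallness of the same integral gives the last assertion. ∎

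### 2.2. Blocks

We use an elementary form of Conley's isolating blocks [C]. Let $K$ be a compact topological manifold cut out by finitely many $C^1$ inequalities, each face being labelled *entrance* or *exit*. Call $K$ a *block* for a $C^1$ function $\Phi$ if at each boundary point there is a vector $v$ with $d\Phi(v)<0$ that points strictly inward across the entrance faces through that point and strictly outward across the exit faces. Call $K$ *essential* if $H_*(K,K^{\rm exit};\mathbb Z_2)\ne0$.

*An essential block contains a critical point.* Otherwise these vectors and $-\nabla\Phi$ patch to a descending flow, which deformation retracts $K$ onto $K^{\rm exit}$.

Blocks persist under $C^1$-small perturbations. The following are essential:

* closed manifolds;
* nonempty compact regular sublevel or superlevel sets;
* the standard boxes around nondegenerate critical points;
* products of essential blocks, by the Künneth formula.

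For a product it suffices to find $v$ tangent to each factor on the boundary of that factor, for all values of the other variables.

## 3. The crown

### 3.1. Uniform nondegeneracy

Index the ring by $j\in\mathbb Z/N$, with $|j|\le N/2$. Let $\theta=(\alpha_j,\zeta_j)_j$, where $\alpha_j\in\mathbb R$ and $\zeta_j=(\sigma_j,\beta_j)\in\mathbb R\times\mathbb R^{n-1}$. Put
$$a_j=a(1+\alpha_j),\qquad x_j=\big(\sqrt{1-|\beta_j|^2}\,e^{i(jb+\sigma_j)},\beta_j\big)\in S^n,$$
$$\|\theta\|^2=\sum_j\big(\alpha_j^2+|\zeta_j|^2+b^{-2}|\zeta_{j+1}-\zeta_j|^2\big).$$
Then $\sup|\zeta_j|\le Cb^{1/2}\|\theta\|$. We work in a ball $\|\theta\|\le r$, where $b^{9/10}\le r\le b^{1/12}$.

Let $K(\varphi)=(2\sin\frac\varphi2)^{2-n}$ and $\mathsf A_0=\sum_{m=1}^{N-1}K(mb)$. Take $a$ within a factor 2 of $1/\mathsf A_0$. Then $a\approx b^{n-2}$ and $Na\to0$. Set
$$t=a^2b^{2-n}\approx b^{n-2},\qquad g_j=(|x-x_j|^2+b^2)^{-\nu},\qquad v=\sum a_jg_j .$$
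The function $v$ is bounded and tends to $0$ in every $L^s$, $s<\infty$. By the implicit function theorem,
$$w\mapsto\tfrac12\|w\|^2-\int F(w-v)+\tfrac12\|\Pi_1(w-v)\|^2$$
has a unique critical point $w$ near $1$, and $w\to1$ in every $W^{2,s}$. Call the critical value $\mathcal G(v)$. Then
$$\mathcal G'(v)=Pw=f(w-v)-P\Pi_1(w-v).\tag{2}$$

Our model for the energy of the crown is
$$\mathcal M(\theta)=\mathcal G(v)-\frac\kappa2\sum_{i\ne j}a_ia_jG(x_i,x_j).$$
At $\theta=0$, the derivatives in $x_j$ vanish by symmetry, and $\partial_{a_j}\mathcal M=\kappa(1+o(1)-a\mathsf A_0)$ is independent of $j$. We fix $a=(1+o(1))/\mathsf A_0$ so that $\mathcal M'(0)=0$. To remove the rotations, we use the slice
$$\Theta=\{\zeta_0=0,\ \beta_{N/4}=0\}.$$

**Lemma 2.** *Let $H=t^{-1}\mathcal M''(0)$. Then $\|H\|\le C\log N$, and the restriction of the form $H$ to $\Theta$ has an inverse bounded uniformly in $N$. Moreover $t^{-1}\mathcal M''(\theta)=H+o(1)$ uniformly for $\|\theta\|\le r$.*

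*Proof.* For a velocity $\dot\theta$, put $d_{ij}=|x_i-x_j|+b$ and
$$\Delta_{ij}=|\dot\alpha_i|+|\dot\alpha_j|+|\dot\zeta_i|+|\dot\zeta_j|+|\dot\zeta_i-\dot\zeta_j|/d_{ij}.$$
For each $m$ we have $\sum_i\Delta_{i,i+m}^2\le C\|\dot\theta\|^2$.

*Step 1: the pair sum.* The $l$-th derivative of the $(i,j)$ term is $O(a^2d_{ij}^{2-n}\Delta_{ij}^l)$. So the second and third derivatives of the pair sum have norm $O(t\log N)$.

At $\theta=0$ the discrete Fourier transform diagonalizes the Hessian. On mode $k$, $|k|\le N/2$, the squared norm is comparable to $|\hat\alpha|^2+(1+k^2)|\hat\zeta|^2$. With $\hat s=ik\hat\sigma$, the quadratic term of the pair sum is
$$\kappa a^2\Big[\nu(\mathsf T_k-\mathsf T_1)|\hat\beta|^2-\tfrac12\big(\mathsf A_k|\hat\alpha|^2-2\mathsf B_k\operatorname{Re}(\bar{\hat\alpha}\hat s)+\mathsf C_k|\hat s|^2\big)\Big].$$
Here, with sums over $\varphi=b,2b,\dots,(N-1)b$,
$$\mathsf A_k=\sum K\cos k\varphi,\qquad \mathsf B_k=-\sum K'\frac{\sin k\varphi}k,$$
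$$\mathsf C_k=\sum K''\frac{1-\cos k\varphi}{k^2},\qquad \mathsf T_k=\sum\frac{1-\cos k\varphi}{(2\sin\frac\varphi2)^n}.$$

*Step 2: the term $\mathcal G$.* With $S=f'(w-v)-P\Pi_1$, we have $\mathcal G''(v)=-S-S(P-S)^{-1}S$. The kernel of $(P-S)^{-1}$ is $O(G)$, by finitely many iterations of the resolvent identity.

Let $Y_i$ be the Killing field with $Y_i(x_i)=\dot x_i$ and $\nabla Y_i(x_i)=0$. Rotation invariance gives $\sum_jY(x_j)\cdot\nabla_{x_j}\mathcal G=0$ for every Killing field $Y$. Differentiating this identity in $(a_i,x_i)$, with $Y=Y_i$, shows that the Hessian of $\theta\mapsto\mathcal G(v)$ is
$$\sum_{i,j}\mathcal G''(v)\Big[a\dot\alpha_ig_i+a_i\dot x_i\cdot\nabla_{x_i}g_i,\ \ a\dot\alpha_jg_j+a_j\big(\dot x_j-Y_i(x_j)\big)\cdot\nabla_{x_j}g_j\Big],\tag{3}$$
up to diagonal terms containing a factor $\nabla_{x_i}\mathcal G=a_i\int w\,\nabla_{x_i}Pg_i$. That factor vanishes at $\theta=0$. It is $O(ab^c)$ on the ball, because $\nabla w$ is uniformly Hölder and $v$ varies by $O(b^c)$ in $L^s$. So these diagonal terms are $o(t)\|\dot\theta\|^2$.

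Since $|\dot x_j-Y_i(x_j)|\le Cd_{ij}\Delta_{ij}$, the $(i,j)$ term of (3) is at most
$$Ca^2d_{ij}^{3-n}\log(4/d_{ij})\,\Delta_{ij}^2 .$$
For $n=4,5$ the sum is $o(t)\|\dot\theta\|^2$.

For $n=3$ the sum is $O(t)\|\dot\theta\|^2$, and the terms with $d_{ij}<\eta$ contribute $O(t\eta|\log\eta|)\|\dot\theta\|^2$. In the remaining terms we may, with error $o(t)$, set $\theta=0$ and replace $\mathcal G''(v)$ and $g_j$ by $\mathcal G''(0)$ and $G(\cdot,x_j)$. Together with Step 1, this proves the first and last assertions.

We need two facts about the symbol of (3), divided by $t$, when $n=3$.

* It is $o(1)$ as $|k|\to\infty$. Indeed, after a smooth truncation at $d_{ij}\sim\eta$, the terms containing $\dot\zeta$ are $O(1/|k|)$, and the remaining term is a Fourier coefficient of a smooth function.
* For fixed $k$, its $(\alpha,\sigma)$ part converges to a multiple of $|\hat\alpha-\hat s|^2$. Indeed, let $\mathsf k(\varphi,\varphi')$ be $\mathcal G''(0)$ evaluated on the Green functions of two points of the ring. The Riemann sums converge to a multiple of
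$$\iint\big(\alpha(\varphi)+\sigma(\varphi)\partial_1\big)\big(\alpha(\varphi')+(\sigma(\varphi')-\sigma(\varphi))\partial_2\big)\mathsf k ,$$
where the derivatives act on $\mathsf k$ only. Two integrations by parts give $\iint\mathsf k\,(\alpha-\sigma')(\varphi)\,(\alpha-\sigma')(\varphi')$.

*Step 3: invertibility.* By $O(n-1)$ symmetry, $\beta$ decouples from $(\alpha,\sigma)$. The rotation modes, namely $\sigma$ with $k=0$ and $\beta$ with $k=\pm1$, lie in $\ker H$. We show that all other blocks are uniformly invertible, by considering sequences $k=k_N\ge0$.

Let $\mathsf S(\vartheta)=\sum_{m\ge1}m^{-n}(1-\cos m\vartheta)$. Then $\mathsf S'''<0$ on $(0,\pi)$. Indeed, $-\mathsf S'''$ equals $\frac12\cot\frac\vartheta2$ for $n=3$ and $\frac{\pi-\vartheta}2$ for $n=4$. For $n=5$ it is strictly concave and vanishes at both ends. Since $(\mathsf S'^2-2\mathsf S\mathsf S'')'=-2\mathsf S\mathsf S'''$, we obtain
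$$2\mathsf S\mathsf S''<\mathsf S'^2\quad\text{on }(0,\pi].\tag{4}$$
(This implies the inequality checked numerically in [MW] for $n=5$.)

Suppose $kb\to\vartheta\in(0,\pi]$. Then
$$b^{n-2}(\mathsf A_k,\mathsf B_k,\mathsf C_k)\to2\big(\mathsf S'',\ (n-2)\mathsf S'/\vartheta,\ (n-1)(n-2)\mathsf S/\vartheta^2\big).$$
The limit determinant has the sign of $(n-1)\mathsf S\mathsf S''-(n-2)\mathsf S'^2$, which is negative by (4).

Suppose $kb\to0$, $k\ne0$ and $n\ge4$. The limit is a positive multiple of $(2,\,2(n-2),\,(n-1)(n-2))$. Its determinant is $2(n-2)(3-n)<0$.

Suppose $kb\to0$, $k\ne0$ and $n=3$. With $l$ running over $\frac12,\frac32,\dots,k-\frac12$, we have
$$K(1-\cos k\varphi)=\sum_l\sin l\varphi,\qquad K\sin k\varphi=\sum_l\cos l\varphi,\qquad\sum_\varphi\sin l\varphi=\cot\tfrac{lb}2 .$$
Differentiating the first two identities gives
$$b\mathsf A_k=2\log\tfrac Nk+O(1)\to\infty,\qquad b(\mathsf A_k-\mathsf B_k)=-\frac bk\sum_l l\cot\tfrac{lb}2\to-2,$$
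$$b(\mathsf A_k-2\mathsf B_k+\mathsf C_k)=-\frac b{k^2}\sum_l l^2\cot\tfrac{lb}2\to-1 .$$
These are the matrix entries in the variables $(\hat\alpha-\hat s,\hat s)$. Step 2 changes the first by $O(1)$ and the others by $o(1)$, so the inverse is bounded.

For $k=0$, $b^{n-2}\mathsf A_0$ has a positive limit, which is infinite if $n=3$.

For the $\beta$ blocks, $b^{n-2}\mathsf T_k/k^2\to2\mathsf S(\vartheta)/\vartheta^2>0$ if $kb\to\vartheta>0$. If $kb\to0$, this quantity tends to $\sum m^{2-n}$ for $n\ge4$, and equals $\log(N/k)+O(1)$ for $n=3$. Hence $b^{n-2}|\mathsf T_k-\mathsf T_1|/(1+k^2)\ge c$ for $k\ne1$. For $n=3$ and fixed $k\ne 1$ it tends to infinity. In every case it dominates the contribution of Step 2.

Finally, $\Theta$ is a complement of the rotation modes. The projection onto them along $\Theta$ is uniformly bounded, because $\sup|\zeta_j|\le Cb^{1/2}\|\theta\|$. ∎

### 3.2. The approximate solution

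Let $U_j=a_j(|x-x_j|^2+\delta_j^2)^{-\nu}$, where $a_j=\big(\delta_j\sqrt{4+\delta_j^2}\big)^\nu$. This is a bubble, and $\delta_j\approx b^2$. Define
$$A^0=\sum_jU_j-w,\qquad h_j=w-\sum_{i\ne j}U_i,\qquad h=h_0,$$
$$Q(u)=\tfrac12\|\Pi_1u\|^2+\tfrac12\sum_{j\ne0}\|\Pi_{U_j}u\|^2,\qquad J^0=I_0+Q+\tfrac12\|\Pi_{U_0}\cdot\|^2 .$$
Put $R^0=(J^0)'(A^0)$ and $\mathcal E(\theta)=J^0(A^0)$. Since $A^0=U_0-h$,
$$\mathcal E(\theta)=E_0+\tfrac12\|h\|^2-\int\mathcal N(U_0,h)+\tfrac12\|\Pi_{U_0}h\|^2+Q(A^0).\tag{5}$$

The profiles $-1$ and $U_j$ satisfy (H). Indeed, $\varepsilon_{ij}\lesssim b^2|i-j|^{-2}$ for two small bubbles, the invariant of the pair $(1,U_j)$ is $O(a^{1/\nu})$, and the two $L^p$ norms are $O(\|v\|_p)+o(1)$.

The *cells* are the balls $C_j=B(x_j,cb)$. From now on, $\theta\in\Theta$, and **$\theta$-velocities have norm at most $r$**. For such a velocity, take $\mathcal T_s=\mathrm{id}+sX$ in the coordinates $(\sigma,\beta)$, with
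$$X=\dot\zeta_j\ \text{ on }C_j,\qquad |X|\le Cr,\qquad|\nabla^kX|\le C_krb^{1-k}.$$
Such an $X$ is obtained by Lipschitz extension and mollification. It vanishes on $C_0$. It can also be made to vanish on one further ball of radius $cb$ that is separated from the cells and lies within $O(b)$ of $x_0$.

**Lemma 3.** *With $d_j=|x-x_j|/b$,*
$$h_j=\eta_j+\mathcal O(rd_j+d_j^2)\ \text{ on }C_j,\qquad \eta_j:=h_j(x_j),\qquad\|\eta\|_{\ell^2}=\mathcal O(r),\tag{6}$$
$$\|R^0\|_{p'}=\mathcal O(\mathcal R_0),\qquad\mathcal R_0=b^{\,n-2-1/n}\,r+b^{(n-1)/p'},\tag{7}$$
$$\mathcal E=NE_0+O(1),\qquad|D(\mathcal E-\mathcal M)|\lesssim rb^{n-1}.\tag{8}$$

*Proof.* We have $D|x-x_j|\lesssim r|x-x_j|$. Thus $DU_j\lesssim rU_j$ and $Dv\lesssim r$. Differentiating the pull-back of (2) and using elliptic estimates gives $|Dw|+b|\nabla Dw|\lesssim r$. Hence $|Dh_j|+b|\nabla Dh_j|\lesssim r$ on $C_j$.

Also $|\nabla w|\le C$. The vector $\sum_{i\ne j}\nabla U_i(x_j)$ vanishes at $\theta=0$, so it is $\lesssim r/b$. Taylor's formula gives the first part of (6). Since $\int|G(\cdot,x_j)-g_j|\lesssim b^2$, we have $\kappa\eta_j=\partial_{a_j}\mathcal M+\mathcal O(b^2)$. Lemma 2 now gives the bound on $\eta$.

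*The residual.* By (2),
$$R^0=\Big[\sum f(U_j)+f(v-w)-f(A^0)\Big]+P\Pi_1\Big(\sum U_j-v\Big)-\sum P\Pi_{U_j}h_j .$$
Let $d=\min_jd_j$. Off the cells, both $\sum U_j-v$ and the bracket are $\mathcal O(d^{1-n})$. There $d^{1-n}$ has $L^1$ norm $\lesssim b^{n-1}$ and $L^{p'}$ norm $\lesssim b^{(n-1)/p'}$.

On $C_j$ the bracket is bounded by $1+U_j^{p-2}|h_j|$, up to logarithms, and its derivative by the same expression with $|h_j|+|Dh_j|$. Since $U_j^{p-2}\approx b^4(b^2+|x-x_j|)^{-4}$, the $L^{p'}(C_j)$ norms satisfy
$$\|U_j^{p-2}\|\lesssim b^{n-2},\qquad\|U_j^{p-2}d_j\|\lesssim b^{n-1}+b^{n/p'},\qquad\|U_j^{p-2}d_j^2\|+\|1\|\lesssim b^{n/p'} .$$
Next, $\Pi_1(\sum U_j-v)=\mathcal O(b^{n-1})$. Finally $|P\Pi_{U_j}h_j|\le CU_j^{p-1}\int U_j^{p-1}|h_j|$, and
$$\int U_j^{p-1}|h_j|\lesssim b^{n-2}\big(|\eta_j|+rb+b^2\big),\tag{9}$$
with the corresponding bound for the derivative. Summing over the cells and using $\|\eta\|_{\ell^{p'}}\le N^{1/n}\|\eta\|_{\ell^2}$ gives (7).

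*The energy.* The equations $PU_j=f(U_j)$ give the identity
$$I_0(A^0)=NE_0+\tfrac12\|w\|^2-\tfrac12\sum_{i\ne j}\langle U_i,U_j\rangle-\int\Big[F(A^0)-\sum F(U_j)+\sum f(U_j)h_j\Big].$$
Moreover
$$\langle U_i,U_j\rangle=\kappa a_jU_i(x_j)+\int f(U_i)\big(U_j-a_jG(\cdot,x_j)\big),$$
and $|U_j-a_jG|\le Ca\,\delta_j^2\,G/(\delta_j+|x-x_j|)^2$. So the pair sum differs from that in $\mathcal M$ by $\mathcal O(b^{n-1})$.

Off the cells, the bracket differs from $F(v-w)$ by $\mathcal O(d^{1-n})$. On $C_j$ the difference is $\lesssim U_j^{p-2}h_j^2+U_j+1$, whose integral is $\lesssim b^{n-1}\eta_j^2+b^n$. The penalties differ from $\frac12\|\Pi_1(w-v)\|^2$ by $\mathcal O(b^{n-1})$, by (9). Applying $D$ to any of these errors gains a factor $r$, by the first paragraph. This proves (8). ∎

The same proof shows that (6) and (7) persist when we add to $X$ a field $X'$ with $|\nabla X'|\lesssim1$, in any region where $|X'|\lesssim\min_j|x-x_j|$.

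Split $\Theta=\Theta^+\oplus\Theta^-$ according to the sign of $H$, and let $K_\Theta=\{\|\theta^\pm\|\le r/2\}$. By Lemma 2 and (8),
$$d\mathcal E(\theta)[\theta^--\theta^+]\le-c\,tr^2\quad\text{on }\partial K_\Theta.\tag{10}$$
So $K_\Theta$ is an essential block for $\mathcal E$. It remains one after adding any function that is $\mathcal O(b^ctr^2)$.

### 3.3. Replacing one bubble

Let $\mathcal D=\{|x-x_0|\ge b^{21/20}\}$.

**Lemma 4.** *Let $q\lesssim b^{1/5}$. Suppose that*

* *$\psi=\mathcal O(qd_0^{-n})$ on $\mathcal D$;*
* *$\psi-\psi(x_j)=\mathcal O(q|j|^{-n}d_j)$ on $C_j$ for $j\ne0$;*
* *$\|\psi\|_{L^1(\mathcal D^c)}=\mathcal O(qb^n)$.*

*Then*
$$-\int_{\mathcal D}\big[\mathcal N(U_0+\psi,h)-\mathcal N(U_0,h)\big]+Q(A^0+\psi)-Q(A^0)=-\kappa\sum_{j\ne0}a_j\psi(x_j)+\mathcal O(qtb),$$
$$\|f(A^0+\psi)-f(A^0)-f(U_0+\psi)+f(U_0)\|_{L^{p'}(\mathcal D)}+\|Q'(\psi)\|_{p'}=\mathcal O(qt).$$

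*Proof.* On $\mathcal D$ we have $\psi/U_0=o(1)$ and $U_0^{p-2}\lesssim b^{-1/5}$. Let $\mathsf w=b^{-1/5}+\sum_{j\ne0}U_j^{p-2}1_{C_j}$.

The part of the first term that is linear in $\psi$ is the integral of $\psi$ against
$$-f(A^0)+f(U_0)-f'(U_0)h=-\sum_{j\ne0}f(U_j)1_{C_j}+\mathcal O(\mathsf w).$$
The Taylor remainder is $\mathcal O(\mathsf w\,q^2d_0^{-2n})$. We have
$$\int_{C_j}f(U_j)=\kappa a_j+\mathcal O(b^n),\qquad\int_{C_j}\big(f(U_j)d_j+U_j^{p-2}\big)\lesssim b^{n-1}.$$
This gives the main term with error $\mathcal O(qb^{n-1})$.

The penalty changes by $\mathcal O(qtb)$. This follows from (9), from $\int|\psi|=\mathcal O(qb^n)$, and from $\sum_{j\ne0}\int U_j^{p-1}|\psi|=\mathcal O(qt)$. The last two bounds and $\|\mathsf w\,d_0^{-n}\|_{L^{p'}(\mathcal D)}\lesssim t$ give the second assertion. ∎

The next statement is attributed to [MW] and used in [SWY1]. We include a proof, since the arXiv version of [MW] is written for $n\ge4$.

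**Lemma 5.** *On $S^3$ there is a nondegenerate sign-changing solution $V$ of $PV=f(V)$.*

*Proof.* Take $r=b^{9/10}$. Lemma 1 applies on $S^3$, without a background, and gives a reduced function $\Phi^0(\theta)$.

As $f$ is a polynomial, the estimates in Lemmas 1 and 3 can be differentiated twice along $\theta+s\dot\theta$, with $\mathcal T_s=\mathrm{id}+sX$. The only bound not obtained by direct differentiation was that on $\|\eta\|_{\ell^2}$. For $D^2\eta$ it follows from $|D^2\eta_j|\lesssim r^2$ and $N^{1/2}r^2\le r$. Hence
$$D^2(\Phi^0-\mathcal M)\lesssim r^2b^2+\mathcal R_0^2\lesssim b^{4/3}r^2 .$$
By (10) and Lemma 2, $\Phi^0$ has a nondegenerate critical point in $\Theta$ for large $N$.

Now $\Theta$ is a slice for the Möbius action on $(N+1)$-tuples of bubbles. So this point is critical among all tuples, and it gives a sign-changing solution $V$. The kernel of the Hessian of $J^0$ in the joint variables (function, bubbles) is tangent to the Möbius orbit.

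Let $Z\in\ker(P-f'(V))$. The last computation in Lemma 1 shows that the derivative of $B\mapsto\Pi_BV$ is invertible. So some velocity of the bubbles keeps every $\Pi_B(V+sZ)$ zero to first order. Together with $Z$, this velocity lies in the kernel of the joint Hessian. Hence $Z$ is tangent to the orbit of $V$. ∎

## 4. Replacing a bubble by the domain

### 4.1. The expansion

Take $r=b^{9/10}$ if $n=3$ and $r=b^{3/10}$ if $n=4,5$. The parameters are $(\theta,z,\xi,O)$, where $O\in SO(n)$ and $\xi$ lies in a compact subset of $\Omega$. We allow two regimes:

1. $\tau=1$, and $u_z(\xi)\ge c$.
2. $n=4$, $\tau\approx b^{2/3}$ and $z=\tau z'$. Here $u_z/\tau$ is bounded, together with its derivatives in $z'$ and in space, and $u_z(\xi)\ge c\tau$.

Velocities of $z/\tau$, $\xi$ and $O$ are bounded. Put
$$W=u_z^{-1/\nu},\qquad\rho_0=t^{1/(n-2)}\approx b,\qquad\rho=\rho_0W(\xi),\qquad e_N=\tau^{-2}b^{\min(n,4)}.$$
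Thus $\rho\approx b$ in regime 1 and $\rho\approx b^{1/3}$ in regime 2, and always $\rho\lesssim r$.

Call a quantity *negligible* if it is $\mathcal O(b^ce_N)$. Our choices give $e_N\lesssim b^ctr^2$. For $n=3,4,5$ they give $\mathcal R_0\approx b^{47/30},\,b^{41/20},\,b^{14/5}$ respectively. So $\mathcal R_0^2$ is negligible, and so is $\tau^{-2}t^2r^2$.

There is a unique bubble $\tilde U$ on $\mathbb R^n$ that agrees with $u_z$ to first order at $\xi$. Indeed, $\tilde U^{-1/\nu}$ is the quadratic polynomial with the same 1-jet as $W$ at $\xi$ and with Hessian
$$\frac{|\nabla W(\xi)|^2+1}{2W(\xi)}\,\mathrm{Id}.\tag{11}$$
Let $\pi$ be the conformal map that takes $-x_0$ to $\xi$ and $U_0$ to $\tilde U$, and whose differential at $-x_0$ has rotation part $O$. Let $e$ be the image of the unit tangent to the unperturbed ring at $-x_0$.

Write $y=\pi(x)-\xi$ and fix a small $s_0>0$. For $|y|\le2s_0$ we have $|y|\le C\rho/d_0$, and the two are comparable on $C_0$. On $\mathcal D$,
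$$\varrho=(U_0/\tilde U)^{1/\nu}=\frac{\rho b}{|x-x_0|^2}\big(1+\mathcal O(b^c)\big).\tag{12}$$

Let $\chi$ be a cutoff equal to $1$ for $|y|\le s_0$ and to $0$ for $|y|\ge2s_0$. Define
$$A=u_z-\chi h,\qquad J=J_z+Q .$$
The profiles are $-1$ and $U_j$, $j\ne0$. Their Euclidean widths are $\lesssim\rho b$ and $\lesssim\rho b/j^2$, so (H) holds.

To the field $X$ of §3.2 we add the velocity of $\pi_s^{-1}$, cut off to the region $|y|\ge s_0$. This field has size $O(\rho b)$ and bounded gradient, and it is supported within $O(\rho b)$ of $x_0$. Then (V) holds. The parts of (5) supported where $\chi=0$ are differentiated without this extra field.

The submersion condition also holds. The variables $(\alpha_0,\xi)$ are local coordinates for the Euclidean width and centre of the profile $-1$. With these fixed, $O$ and the other components of $\theta$ move the $U_j$, $j\ne0$, arbitrarily.

**Proposition 6.** *Up to an additive constant and a negligible term,*
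$$\Phi=\mathcal E(\theta)+\mathcal J(z)+c_nt\rho_0^2\Big(W\partial_e^2W-\tfrac12|\nabla W|^2\Big)(\xi)-\tfrac\lambda2\Lambda_NW(\xi)^2 .\tag{13}$$
*Here $c_n>0$, and $\Lambda_N\ge0$ depends only on $N$. We have $\Lambda_N+t\rho_0^2\approx b^{\min(n,4)}$. If $n=4,5$, then $t\rho_0^2=o(\Lambda_N)$.*

*Proof.* Since $u_z$ is critical for $J_z$,
$$J(A)=\mathcal J(z)+\tfrac12\|\chi h\|^2-\tfrac\lambda2\int_\Omega(\chi h)^2dy+\tfrac M2\|\Pi_E\chi h\|^2-\int\mathcal N(u_z,\chi h)+Q(A).$$
We compare this with (5), and we compare $R$ with $\chi R^0$, region by region.

*The region $|y|\ge s_0$.* On the sphere it lies within $O(\rho b)$ of $x_0$. There $h=\mathcal O(r)$ and $\nabla h=\mathcal O(1/b)$. So $\|\chi h\|^2-\|h\|^2$, the nonlinear terms and $\|[P,\chi]h\|_{p'}^2$ are
$$\mathcal O\big((\rho b)^{n-2}r^2\big)=\mathcal O(\tau^{-2}t^2r^2).$$
The same bound holds for $\|(1-\chi)Q'(A^0)\|_{p'}^2$ and, by (9), for $\|\Pi_{U_0}h\|^2$.

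*The rest of $\mathcal D^c$.* Here $c\rho b^{-1/20}\le|y|\le2s_0$. In the Euclidean picture, (6) reads
$$h=\mathcal O\Big(\tau(\rho/|y|)^{n-2}\big(r+\rho^2/|y|^2\big)\Big).$$
Since $\tau^2\rho^{n-2}\approx t$, the integral of $h^2$ over this region is negligible. The functions $u_z$ and $\tilde U$ are bounded here. So this integral controls the $\lambda$-term, the nonlinear terms, and the squares of the corresponding residuals.

*The $\lambda$-term on $\mathcal D$.* Define
$$\Lambda_N=\int_{\mathcal D}\frac{\rho_0^2b^2}{|x-x_0|^4}\,h^2\,dx\quad\text{at }\theta=0 .$$
We have $\int_{C_j}U_j^2\approx b^{\min(n,4)}$ and $h\lesssim1$ off the cells. With (6), this gives $\Lambda_N\lesssim b^{\min(n,4)}$. Varying $\theta$ changes the integral by $\mathcal O(rb^{\min(n,4)})$. By (12), the $\lambda$-term is $-\frac\lambda2\Lambda_NW(\xi)^2$ up to a negligible error.

Integrating only over $|x-x_1|\le b^{3/2}$ gives $\Lambda_N\ge ct\rho_0^2\log N$ for $n=4$ and $\Lambda_N\ge cb^4$ for $n=5$. This proves the assertions about $\Lambda_N$.

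In the Euclidean picture, $h$ is bounded by a sum of multiples of functions $|y-y_j|^{2-n}$, with total coefficient $\lesssim\tau\rho^{n-2}$. Hence
$$\|h\|^2_{L^{p'}(\pi\mathcal D,\,dy)}=\mathcal O(t\rho^4b^{-3/20}),$$
which is negligible. Together with the previous region, this controls the residual $\lambda\chi h$ and the term $\Pi_E\chi h$.

*The remaining terms.* Apply Lemma 4 to $\psi=A-A^0$ with $q=\rho^2$. Where $\chi=1$, we have $\psi=U_0\,\omega(y)$ with $\omega=u_z/\tilde U-1$. For all parameter values, $\omega$ vanishes to second order at $y=0$. So $\omega=\mathcal O(\rho^2/d_0^2)$, and the hypotheses hold. The error $qtb$ and the square of the residual $qt$ are negligible.

For $0<|j|\le b^{-1/10}$,
$$a_jU_0(x_j)=t|j|^{2-n}\big(1+\mathcal O(b^c)\big),\qquad \pi(x_j)-\xi=-\frac\rho j\big(e+\mathcal O(b^c)\big).$$
The larger $j$ contribute a negligible amount. So the main term in Lemma 4 is
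$$-\kappa\Big(\sum_{m\ge1}m^{-n}\Big)t\rho^2\,\partial_e^2\omega(0).$$
By (11), $W(\xi)^2\partial_e^2\omega(0)=-\nu\big(W\partial_e^2W-\frac12|\nabla W|^2-\frac12\big)(\xi)$.

This proves (13) for $J(A)$, and shows that $\|R\|_{p'}=\mathcal O(\mathcal R)$ with $\mathcal R^2$ negligible. Lemma 1 completes the proof. ∎

### 4.2. Ground states as backgrounds

Let $E^-$ be spanned by the eigenfunctions with eigenvalue at most $\lambda$. A *ground state* is a minimizer of $I_\lambda$ on the Nehari–Pankov manifold
$$\mathcal S=\{u\notin E^-:\ I_\lambda'(u)=0\text{ on }\mathbb Ru\oplus E^-\}.$$
Every ground state is a solution.

For $n=3$ and $\lambda<\lambda_1$, let $G_\lambda(y,\xi)=|y-\xi|^{-1}-H_\lambda(y,\xi)>0$ be $4\pi$ times the Dirichlet Green function of $-\Delta-\lambda$. The Robin function $\varphi_\lambda(\xi)=H_\lambda(\xi,\xi)$ is smooth and tends to $+\infty$ at $\partial\Omega$.

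Ground states are known to exist in the following cases [BN, SWW, D]:

* $n=5$ and $\lambda>0$;
* $n=4$ and $\lambda>0$ is not an eigenvalue;
* $n=3$, $\lambda<\lambda_1$ and $\min\varphi_\lambda<0$.

In these cases, if $\lambda<\lambda_1$, the ground state level is below $E_0$, so the positive ground states form a compact set.

**Lemma 7.** *In these cases, let $\mathcal K$ be the set of positive ground states if $\lambda<\lambda_1$. If $\lambda\ge\lambda_1$, let $\mathcal K=\{u_0\}$, where $u_0$ is a ground state assumed to be an isolated solution. Then there is a background, defined for $z$ near $\Pi_E\mathcal K$, with $u_{\Pi_Eu}=u$ for $u\in\mathcal K$. The function $\mathcal J$ has essential blocks in arbitrarily small neighbourhoods of $\Pi_E\mathcal K$.*

*Proof.* The Hessian $I_\lambda''$ is a compact perturbation of the identity. Choose $M$, and then $E\supset E^-$, so large that $I_\lambda''+M\Pi_E\ge\frac14$ on a fixed neighbourhood of $\mathcal K$, and $(1-\Pi_E)\mathcal K$ is much smaller than that neighbourhood. Strict convexity and the implicit function theorem give local minimizers $u_z$. Critical points of $\mathcal J$ correspond to solutions.

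For $u\in\mathcal K$ and $\psi\in E^-$,
$$I_\lambda''(u)[su+\psi]^2=\int(|\nabla\psi|^2-\lambda\psi^2)-\gamma\int|u|^{p-2}\big((p-2)(su+\psi)^2+\psi^2\big).$$
This form is negative definite, by unique continuation. Since $\mathcal J(\Pi_Eu')\le I_\lambda(u')$ for $u'$ near $\mathcal K$, the Hessian of $\mathcal J$ is negative definite along the leaves $\mathbb R_+z+E^-$. Let $\Sigma$ be the manifold of leafwise maxima near $\Pi_E\mathcal K$.

We claim that $\Pi_E\mathcal K$ is a strict local minimum set of $\mathcal J|_\Sigma$. We have $I_\lambda(u_z)\le\mathcal J(z)$, with equality on $\Pi_E\mathcal K$. So at $u\in\mathcal K$, $I_\lambda''(u)$ is negative definite on the tangent space to the image of the leaf under $z\mapsto u_z$. It is nonnegative on $T_u\mathcal S$, so these spaces are transversal.

Hence, for $z\in\Sigma$ near $\Pi_E\mathcal K$, some nearby $\tilde z$ in the same leaf has $u_{\tilde z}\in\mathcal S$. Then
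$$\mathcal J(z)\ge\mathcal J(\tilde z)\ge I_\lambda(u_{\tilde z})\ge\min_{\mathcal S}I_\lambda,$$
and equality forces $z\in\Pi_E\mathcal K$. This proves the claim.

There are regular values of $\mathcal J|_\Sigma$ arbitrarily close to this minimum. For an isolated solution this is clear. For positive ground states it follows from Sard's theorem, because $\mathcal J$ is smooth. (The map $u\mapsto f(u)$ is smooth on the interior of the positive cone of $C^1_0(\bar\Omega)$.) The required block is a regular sublevel set of $\mathcal J|_\Sigma$ times a small ball in the leaves. ∎

**Proposition 8.** *Under the hypotheses of Lemma 7, and also when $n=4$ and $\lambda$ is an eigenvalue, (BN) has sign-changing solutions of arbitrarily large energy.*

*Proof.* By Lemma 1 and (8), it suffices to find an essential block for (13) along a sequence $N\to\infty$. In the variable $\theta$ we use $K_\Theta$.

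Assume first the hypotheses of Lemma 7. Use regime 1 and the block for $\mathcal J$. Divide the terms of (13) that depend on $(\xi,O)$ by $\Lambda_N+t\rho_0^2$. Along a subsequence they converge in $C^1$ to
$$\Phi_\infty=c_1\big(W\partial_e^2W-\tfrac12|\nabla W|^2\big)-c_2W^2,$$
where $c_1,c_2\ge0$ are not both zero. Let $d$ denote the distance from $\xi$ to $\partial\Omega$.

*Case $c_1=0$.* This includes $n=4,5$. Here $\Phi_\infty$ is an increasing function of $u_z(\xi)$. If $\lambda<\lambda_1$, Hopf's lemma shows that $\{d\ge s_1\}\times SO(n)$ is an essential block for small $s_1$. If $\mathcal K=\{u_0\}$, use $\{u_0\ge s_1\}\times SO(n)$ for a small positive regular value $s_1$.

*Case $c_1>0$.* Then $n=3$ and $u_z>0$. Near the boundary, $u_z=kd\,(1+O(d))$ with $k>0$ a function on $\partial\Omega$. Put $\mathfrak q=3(e\cdot\nabla d)^2-1$. Then
$$\Phi_\infty=2c_1k^{-4}d^{-6}\big(\mathfrak q+O(d)\big),$$
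and this may be differentiated in $e$ and along $d\,\partial_d$.

For small $s_1$, let $K=\{d\ge s_1(1+|\mathfrak q|)\}\subset\Omega\times SO(3)$. Take $v=\mathfrak q\,d\,\partial_d-\nabla_e\mathfrak q$, lifted to $SO(3)$. Since $0$ is a regular value of $e\mapsto\mathfrak q$,
$$d\Phi_\infty(v)=-2c_1k^{-4}d^{-6}\big(6\mathfrak q^2+|\nabla_e\mathfrak q|^2+O(d)\big)<0 .$$
The derivative of $d-s_1(1\pm\mathfrak q)$ along $v$ is $\mathfrak qd\pm s_1|\nabla_e\mathfrak q|^2$. So the face $\mathfrak q\ge0$ is an entrance and the face $\mathfrak q\le0$ is an exit.

The set $K$ is connected, while the sign of $e\cdot\nabla d$ disconnects the entrance face. Hence $H_1(K,K^{\rm entrance})\ne0$, and $K$ is essential by Lefschetz duality.

*Eigenvalues in dimension 4.* Let $E=\ker(-\Delta-\lambda)$ and $M=1$. Then $0$ is a nondegenerate critical point of $J_z$ at $z=0$. For small $z$,
$$u_z=z+O(|z|^3),\qquad\mathcal J(z)=-\int F(z)+O(|z|^6).$$
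Use regime 2 with $\tau=\Lambda_N^{1/6}$. By (13), up to a constant, $\tau^{-4}(\Phi-\mathcal E)$ converges locally in $C^1$ to
$$-\int F(z')-\frac\lambda{2\,z'(\xi)^2}\qquad\text{on }\{(z',\xi,O):z'(\xi)>0\}.$$
Its superlevel sets are compact, and a nonempty regular one is an essential block. ∎

## 5. Dimension three without a ground state

**Proposition 9.** *Let $n=3$, $0<\lambda<\lambda_1$ and $\varphi_\lambda\ge0$ in $\Omega$. Then (BN) has sign-changing solutions of arbitrarily large energy.*

The proof occupies this section. The background is $E=\{0\}$, $u_z=0$. We now set
$$r=b^{1/12},\qquad\rho=t^{1/5}.$$
Then $a=\rho^{5/2}b^{1/2}$, $b\approx\rho^5$, $\mathcal R_0\lesssim\rho^{15/4}$ and $\rho^6\lesssim b^ctr^2$.

### 5.1. Dipoles

Let $V$ be given by Lemma 5. For $\Gamma\in SO(4)$, view $V\circ\Gamma$ on $\mathbb R^3$ by a fixed stereographic projection, and dilate it by a factor $s>0$. At infinity the result is
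$$\frac{\mathfrak m}{|x|}+\frac{\mathbf d\cdot x}{|x|^3}+O(|x|^{-3}).$$
Here $s^{-1/2}\mathfrak m$ and $s^{-3/2}\mathbf d$ are fixed multiples of the value and the gradient of $V\circ\Gamma$ at the pole.

By Hopf's lemma, $V$ has a zero at which its gradient does not vanish. At such points $(s,\Gamma)\mapsto(\mathfrak m,\mathbf d)$ is a submersion. So $\mathcal Z=\{\mathfrak m=0,\ \mathbf d=e_1\}$ is a nonempty manifold.

Let $\mathfrak m$ be small, let $\mathbf d$ be near a compact part of the positive $e_1$-axis, and let $\omega$ lie in a compact part of $\mathcal Z$. We can then use $(\mathfrak m,\mathbf d,\omega)$ as coordinates and write the function as $V_{\mathfrak m,\mathbf d,\omega}$. We arrange that $V_{0,\mathbf d,\omega}$ is a rotation and dilation of $V_{0,e_1,\omega}$. Then
$$\|V_{0,\mathbf d,\omega}\|_{L^2(\mathbb R^3)}^2=\mathcal C(\omega)|\mathbf d|^{4/3},\qquad V_{\mathfrak m,\mathbf d,\omega}-V_{0,\mathbf d,\omega}=O\Big(\frac{|\mathfrak m|}{1+|x|}\Big).\tag{14}$$
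The smooth positive function $\mathcal C$ is comparable to $s^2$, so it is proper on $\mathcal Z$.

### 5.2. A crown with one dipole

Use the stereographic coordinate $x\in\mathbb R^3$ that is centred and isometric at $x_0$, with the unperturbed ring along the $e_1$-axis. For $\ell$ in the range just described for $\mathbf d$, put
$$B(x)=\delta^{-1/2}V_{\mathfrak m,\mathbf d,\omega}\Big(\frac{x+b\rho^{1/2}\ell}{\delta}\Big),$$
$$\delta=b\rho^2,\qquad\mathfrak m=\rho^{3/2}(1+\alpha_0),\qquad\mathbf d=(1+\alpha_0)\ell .$$
About its own centre, $B$ has monopole $a_0$ and dipole $a_0b\rho^{1/2}\ell$. Its dipole about $x_0$ is therefore zero. To $X$ we add a field that carries this centre along and is supported within $\frac12b\rho^{1/2}|\ell|$ of it.

Taylor's formula gives, on $\mathcal D$,
$$\psi:=B-U_0=-\frac{a_0b^2\rho}2\,\frac{3(\ell\cdot x)^2-|\ell|^2|x|^2}{|x|^5}+\text{error},$$
where the error is $\mathcal O(b^c\rho d_0^{-3})$ on the sphere. The bound $\psi=\mathcal O(\rho d_0^{-3})$ holds down to $|x|=2b\rho^{1/2}|\ell|$. Inside that ball, $B$ and $U_0$ have $L^1$ norm $\mathcal O(\rho b^3)$. So Lemma 4 applies with $q=\rho$.

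On $\mathcal D^c$ we have $h=\mathcal O(1)$. Moreover
$$\int\hat B^4\lesssim\delta\approx\rho^7,\qquad\|\hat B^4\|_{6/5}+\int\hat B^5|h|\lesssim\delta^{1/2},$$
and $U_0$ satisfies better bounds.

Let $A^1=B-h$ and $J^1=I_0+Q+\frac12\|\Pi_B\cdot\|^2$, and let $R^1=(J^1)'(A^1)$. Comparing with (5), we obtain
$$J^1(A^1)=\mathcal E(\theta)+I_0(V)-E_0+\rho^6\big(c_0(2\ell_1^2-|\ell^\perp|^2)+\mathcal O(b^c)\big),\qquad\|R^1\|_{6/5}=\mathcal O(\rho^{7/2}),\tag{15}$$
where $\ell=(\ell_1,\ell^\perp)$ and $c_0=4\pi\sum_{m\ge1}m^{-3}$.

### 5.3. Placing the crown in $\Omega$

For $Y$ in a compact subset of $\mathbb R^3\setminus\mathbb Ze_1$, the bound $h(x_0)=\mathcal O(r)$ gives
$$A^1(bY)=\frac ab\big(\Psi(Y)+\mathcal O(b^c)\big),\qquad\Psi(Y)=\frac1{|Y|}+\sum_{j\ne0}\Big(\frac1{|Y-je_1|}-\frac1{|j|}\Big).$$
The function $\Psi$ is harmonic and $e_1$-periodic. It is positive on the axis, as one sees on $(0,1)e_1$ by pairing $j$ with $-j$.

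Let $\Xi(Y)=|Y|\Psi(Y)$. On the interval $(1,2)e_1$, $\Xi$ tends to $+\infty$ at both ends, and
$$\partial_1^2\Xi=\sum_j2j\,|Y-je_1|^{-3}>0 .$$
So $\Xi$ has a critical point $Y_*$ on this interval, with $\Xi(Y_*)>0$. It is nondegenerate, because $\Xi$ is axially symmetric and is a harmonic function of $Y/|Y|^2$.

For $Y$ near $Y_*$, $m>0$, $\xi\in\Omega$ and $O\in SO(3)$, define
$$\pi(x)=\xi+y,\qquad y=\mu\rho b\,O\frac{x-bY}{|x-bY|^2},\qquad\mu=\frac{m^2}{\Psi(Y)^2}.$$
In this picture $A^1$ becomes $\tilde A(y)=(\mu\rho b)^{1/2}A^1(x)/|y|$. Its monopole at infinity is
$$\mathsf m=(\mu\rho b)^{1/2}A^1(bY)=\rho^3\big(m+\mathcal O(b^c)\big).$$

For the variations, take the field of §3.2 to vanish near $bY$. Add a field that equals $b\dot Y$ near $bY$ and is supported within $cb$ of it. Add also the remaining velocity of $\pi_s^{-1}$, cut off to $|y|\ge s_0$. The total field has bounded gradient, and $|Dy|\lesssim\rho+|y|$.

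Put $T=\tilde A-\mathsf m(\rho^2+|y|^2)^{-1/2}$. For $|y|\ge C\rho$ we have $T=\mathcal O(\rho^4|y|^{-2})$, with the corresponding bounds on derivatives. For $|y|\le C\rho$, (14) shows that $T$ is the image of the pure dipole $\delta^{-1/2}V_{0,\mathbf d,\omega}$, plus terms bounded by multiples of functions $|y-y_j|^{-1}$ with total coefficient $\lesssim\rho^3$. The dipole has Euclidean scale $\rho^3\mu|Y|^{-2}(1+\mathcal O(b^c))$. Therefore, over $|y|\le C$,
$$\int T^2=\rho^6\Big(\mathcal C(\omega)|\ell|^{4/3}\frac{m^4}{\Xi(Y)^4}+\mathcal O(b^c)\Big),\qquad \|T\|_{6/5}+\Big\|T\,\frac{\rho+|y|}{|y|^2}\Big\|_1=\mathcal O(\rho^4).\tag{16}$$

### 5.4. Two crowns

Take two such crowns with independent parameters, at distinct points $\xi^1,\xi^2$. Let $y^i$ be the displacement from $\xi^i$, and let $\chi_i$ be cutoffs as in §4.1 with disjoint supports. With $\epsilon_1=1$ and $\epsilon_2=-1$, set
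$$A=\sum_{i=1}^2\epsilon_i\Big[\mathsf m_iG_\lambda(\cdot,\xi^i)+\chi_i\Big(\tilde A_i-\frac{\mathsf m_i}{|y^i|}\Big)\Big]\in H^1_0(\Omega).$$
Let $J=I_\lambda+Q_1+Q_2$, where $Q_i$ is the full penalty of the $i$-th crown.

The square roots of the Euclidean widths of all profiles have sum $\lesssim\rho^{3/2}$. With §3.2, this gives (H). When the parameters of one crown vary, we work in its spherical picture. The other crown is then carried along rigidly, and (V) holds.

The submersion condition holds as well. The variables $(Y,m,\xi,O)$ parametrize an open set of conformal maps, and $(\theta,\ell,\omega)$ parametrize all nearby configurations on $S^3$ modulo rotations.

**Lemma 10.** *Up to a constant, $\Phi=\mathcal E(\theta^1)+\mathcal E(\theta^2)+\rho^6(\Phi_\infty+\mathcal O(b^c))$, where*
$$\begin{aligned}\Phi_\infty={}&\sum_{i=1}^2\Big[c_0\big(2\ell_{i,1}^2-|\ell_i^\perp|^2\big)-\frac\lambda2\,\frac{\mathcal C(\omega_i)m_i^4}{\Xi(Y_i)^4}|\ell_i|^{4/3}\Big]\\&+2\pi\Big[\varphi_\lambda(\xi^1)m_1^2+\varphi_\lambda(\xi^2)m_2^2+2G_\lambda(\xi^1,\xi^2)m_1m_2\Big].\end{aligned}$$

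*Proof.* On $\operatorname{supp}\chi_i$ write $\epsilon_iA=\tilde A_i-k_i$. Where $\chi_i=1$, with $i'$ the other index,
$$k_i=\mathsf m_iH_\lambda(\cdot,\xi^i)+\mathsf m_{i'}G_\lambda(\cdot,\xi^{i'}).$$
The function $H_\lambda-(1-\cos\sqrt\lambda|y|)/|y|$ is smooth. So $k_i=\mathcal O(\rho^3)$, $|\nabla k_i|\lesssim\rho^3$ and $\Delta k_i=\mathcal O(\rho^3(\rho+|y^i|)|y^i|^{-2})$. Also
$$(-\Delta-\lambda)A=\sum_i\epsilon_i\Big[-\chi_i\Delta\tilde A_i-\lambda\chi_iT_i+\mathcal O(\rho^4|y^i|^{-2})\Big].\tag{17}$$
Where $\chi_i\ne1$, the functions $\Delta\tilde A_i$, $f(\tilde A_i)$ and the densities of $Q_i$ are $\mathcal O(\rho^{15/2}|y^i|^{-5})$. They do not affect the estimates below.

On the $i$-th sphere, $k_i$ is $\mathcal O(\rho b)$ divided by the distance to the pole. The cell estimates of Lemma 3 and $\|\hat B^4\|_{6/5}\lesssim\rho^{7/2}$ then give
$$\|f(\tilde A_i-\chi_ik_i)-f(\tilde A_i)\|_{6/5}+\|Q_i'(\chi_ik_i)\|_{6/5}=\mathcal O(\rho^{9/2}).\tag{18}$$
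By (15)–(18), $\|R\|_{6/5}=\mathcal O(\rho^{7/2})$. Lemma 1 yields $\Phi=J(A)+\mathcal O(\rho^7)$.

Multiply (17) by $A/2$ and use (16). This gives
$$\tfrac12\int(|\nabla A|^2-\lambda A^2)=\sum_i\Big[\tfrac12\|\tilde A_i\|^2-\tfrac12\langle\tilde A_i,\chi_ik_i\rangle-\tfrac\lambda2\int\chi_iT_i^2\Big]+\mathcal O(\rho^7).$$
By (18), and since $f(\tilde A_i)-Q_i'(\tilde A_i)=-\Delta\tilde A_i-R_i^1$,
$$-\int F(A)+\sum_iQ_i(A)=\sum_i\Big[-\int F(\tilde A_i)+Q_i(\tilde A_i)+\langle\tilde A_i,\chi_ik_i\rangle\Big]+\mathcal O(\rho^{13/2}).$$
Finally, write $\tilde A_i=\mathsf m_i(\rho^2+|y^i|^2)^{-1/2}+T_i$. By (16),
$$\langle\tilde A_i,\chi_ik_i\rangle=4\pi\mathsf m_ik_i(\xi^i)+\mathcal O(\rho^7).$$
Adding these formulas and inserting (15) and (16) proves the lemma. ∎

*Proof of Proposition 9.* By (10), it suffices to find an essential block for $\Phi_\infty$. Substitute
$$\ell_i=\big(\mathcal C(\omega_i)\,m_i^4\,\Xi(Y_i)^{-4}\big)^{3/2}\tilde\ell_i .$$
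The $i$-th bracket becomes
$$\mathcal C(\omega_i)^3\,\Xi(Y_i)^{-12}\,m_i^{12}\,\mathfrak p(\tilde\ell_i),\qquad\mathfrak p(\ell)=c_0(2\ell_1^2-|\ell^\perp|^2)-\tfrac\lambda2|\ell|^{4/3}.$$
The function $\mathfrak p$ has a nondegenerate critical point $\ell_*$ on the positive axis, with $\mathfrak p(\ell_*)<0$. It is a minimum along the axis and a maximum transversally.

For each $i$, take small standard boxes around $\ell_*$ and $Y_*$, a regular sublevel set of $\mathcal C$ close to its minimum, and all of $SO(3)$. By the product form above, these are essential blocks in their own variables, for $m_i$ in any compact subset of $(0,\infty)$. On them the coefficient of $m_i^{12}$ is as close as we wish to a constant $-K_0<0$.

It remains to find an essential block in $(m,\xi)$ for
$$2\pi\big[\varphi_\lambda(\xi^1)m_1^2+\varphi_\lambda(\xi^2)m_2^2+2G_\lambda(\xi^1,\xi^2)m_1m_2\big]-K_0(m_1^{12}+m_2^{12}).$$
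In the variables $(m_1^2,m_2^2)$ this function has negative definite Hessian. Since $\varphi_\lambda\ge0$ and $G_\lambda>0$, it has a unique maximum point $m(\xi)$ with $m_1,m_2>0$, which depends smoothly on $\xi=(\xi^1,\xi^2)$. The maximum value tends to $+\infty$ when either point approaches $\partial\Omega$ or the two points collide.

A regular sublevel set of this value, times a small ball in the coordinate $m-m(\xi)$, is therefore an essential block. We fix it first, and then choose the other factors small enough.

For all large $N$, Lemma 1 gives a sign-changing solution with energy $2NE_0+O(1)$. ∎

## 6. Proof of the Theorem

Let $0<\lambda<\lambda_1$. If $n=4,5$, or if $n=3$ and $\min\varphi_\lambda<0$, apply Proposition 8. If $n=3$ and $\varphi_\lambda\ge0$, apply Proposition 9. In each case we obtain sign-changing solutions with unbounded energies.

Let $n=4,5$ and $\lambda\ge\lambda_1$. Testing against the first eigenfunction shows that every nontrivial solution changes sign. If $n=4$ and $\lambda$ is an eigenvalue, Proposition 8 applies directly. In the other cases a ground state exists. If there were only finitely many solutions, it would be isolated, and Proposition 8 would give infinitely many, a contradiction. ∎
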